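\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bx}{\mathbf{x}}

\title[Manin's conjecture for $\Mb_{0,n}$]{Manin's conjecture for the moduli space of stable curves in genus 0}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove Manin's conjecture over $\Q$ for $\Mb_{0,n}$ in its log canonical embedding, for every $n\geq 5$. The number of rational points of $M_{0,n}$ of height at most $B$ is asymptotic to a constant times $B^{2/(n-3)}(\log B)^{n-1}$, and the constant is the one predicted by Batyrev and Tschinkel. The main ideas are to count configurations on average over all plane lattices, and to control the points near the boundary by induction along the forgetful maps. We also prove the Manin--Peyre conjecture for the GIT quotients $(\PP^1)^n/\!/\mathrm{PGL}_2$. This extends to all dimensions the asymptotic formulas of de la Bret\`eche for the quintic del Pezzo surface and the Segre cubic.
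\end{abstract}
\maketitle

\section*{Introduction}
Let $X$ be a smooth projective rational variety over $\Q$, with a height attached to a big divisor class $L$. Manin's conjecture \cite{FMT89,BM90} predicts that, outside an exceptional set, the number of rational points of height at most $B$ is asymptotic to a constant times $B^a(\log B)^{b-1}$. Here $a$ is the least number for which $K_X+aL$ is pseudoeffective, and $b$ is the codimension of the smallest face of the pseudoeffective cone containing $K_X+aL$. The constant was predicted by Peyre \cite{Pey95} for $L=-K_X$, and by Batyrev and Tschinkel \cite{BT98} for other classes.

We consider the moduli space $\Mb_{0,n}$ of stable $n$-pointed rational curves. Its anticanonical class is not big when $n\geq7$, and its natural polarization is the log canonical class $\kappa=K+\Delta$, where $\Delta$ is the boundary. This class is the pullback of $\mathcal{O}(1,\ldots,1)$ under the embedding $\Mb_{0,n}\subset\PP^1\times\cdots\times\PP^{n-3}$ of \cite{KT09}. Write a point of $M_{0,n}$ as $x=(x_1,\ldots,x_n)$ with $(x_1,x_2,x_3)=(\infty,0,1)$. The height defined by the embedding is then $H=\prod_vH_v$, where $v$ runs over the places of $\Q$ and
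\[
H_v(x)=\prod_{m=4}^n\ \max_{2\leq k<m}\ \prod_{2\leq l<m,\ l\neq k}|x_m-x_l|_v .
\]
Put
\[
\theta=\theta_n=\frac{2}{n-3},\qquad \alpha_n=\frac{2^{2-n}}{(n-2)\,(n-2)!},\qquad \sigma_v=\int_{\Q_v^{n-3}}\frac{dx_4\cdots dx_n}{H_v(x)^{\theta}} .
\]
Our main result is that the conjecture holds, with the boundary as the exceptional set:
\begin{theorem}\label{main}
For every $n\geq5$, as $B\to\infty$,
\[
\#\{x\in M_{0,n}(\Q):H(x)\leq B\}\sim C_n\,B^{2/(n-3)}(\log B)^{n-1},
\]
where $C_n=\alpha_n\theta^{n-1}\sigma_\infty\prod_p(1-1/p)^n\sigma_p$ is the constant of Batyrev and Tschinkel.
\end{theorem}

The surface $\Mb_{0,5}$ is the split quintic del Pezzo surface, and on it $\kappa=-K$. Manin's conjecture for this surface was proved by de la Bret\`eche \cite{Bre02}. Browning \cite{Bro22} gave another proof, and Bernert and Derenthal \cite{BD24} treated number fields. The threefold $\Mb_{0,6}$ contracts to the Segre cubic. For the height of that cubic, Vaughan and Wooley \cite{VW95} found the order of growth and de la Bret\`eche \cite{Bre07} proved the asymptotic formula. We know of no earlier asymptotic formula for an ample height on $\Mb_{0,n}$ with $n\geq6$. For $n\geq7$ the Cox ring of $\Mb_{0,n}$ is not finitely generated and its pseudoeffective cone is not polyhedral \cite{CT15,Mul25,Bra26}, so the usual parametrization by generators of the Cox ring is unavailable.

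The quintic surface and the Segre cubic are the first two of the symmetric GIT quotients $(\PP^1)^n/\!/\mathrm{PGL}_2$, $n\geq5$. Let $Y_n$ be this quotient if $n$ is odd, in which case it is a smooth Fano variety. If $n$ is even, let $Y_n$ be the small resolution described in Section~\ref{quotient}. On the way to Theorem~\ref{main} we prove the conjecture, with equidistribution, for all of these:
\begin{theorem}\label{git}
Let $n\geq5$. Let $H_0$ be the height attached to an adelic metric on $-K_{Y_n}$, and let $\tau_0$ be its Tamagawa measure. For every continuous function $f$ on $Y_n(\A)$,
\[
\sum_{x\in M_{0,n}(\Q),\ H_0(x)\leq B}f(x)=\Big(\alpha_n\int f\,d\tau_0+o(1)\Big)B(\log B)^{n-1}.
\]
\end{theorem}
Both theorems are cases of Theorem~\ref{general}, which allows a cone of polarizations on $\Mb_{0,n}$ and arbitrary adelic metrics. We obtain no error terms. The anticanonical class of $\Mb_{0,6}$ lies outside this cone and is not treated.

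To prove Theorem~\ref{git}, we view a rational point as an $n$-tuple of primitive vectors in a plane lattice, and we average over the lattice. Such averaging goes back to Siegel \cite{Sie45} and is familiar from Bhargava's counts of orbits \cite{Bha05}. In our problem the cusp of the space of lattices contributes to the main term. The passage from $Y_n$ to $\Mb_{0,n}$ is not formal, since the ratio $H_0/H^\theta$ is unbounded: it is large when three or more marked points are close at some place. We show that such configurations are rare by forgetting a well-chosen marked point and counting in the fibers. This step is in the spirit of the upper bounds for conic bundle surfaces in \cite{HB97,BS14}.

The paper is organized as follows. Section~\ref{prelim} describes the heights and the predicted constants. Section~\ref{lattices} contains the lattice point counts, and Section~\ref{gitsection} deduces Theorem~\ref{git} from them. Section~\ref{upper} proves the upper bound near the boundary, and Section~\ref{asymptotic} completes the proof of Theorem~\ref{main}.

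\section{Preliminaries}\label{prelim}
In this section we express the heights in terms of distances between marked points, and we compute the invariants that enter the conjecture. Throughout, $n\geq5$, $B\geq2$ and $G=\mathrm{PGL}_2$. Implied constants may depend on $n$ and on the chosen metrics.

\subsection{Boundary divisors and their local heights}
The boundary divisors $\Delta_S$ of $\Mb_{0,n}$ are indexed by \emph{splits}, that is, unordered partitions $\{S,S^c\}$ of $\{1,\ldots,n\}$ with at least two elements in each part. We call a split \emph{large} if each part has at least three elements. Write $k=|S|$. By \cite[Lemma 3.5]{KM96}, $K=\sum_S\big(\frac{k(n-k)}{n-1}-2\big)\Delta_S$. Hence
\begin{gather}
\theta\kappa=\sum_S\beta_{n,k}\,\Delta_S,\qquad \beta_{n,k}=\frac{2(k-1)(n-k-1)}{(n-1)(n-3)},\label{beta}\\
K+\theta\kappa=\sum_{S\text{ large}}\frac{(k-2)(n-k-2)}{n-3}\,\Delta_S.\label{adjoint}
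\end{gather}

Represent the marked points by vectors $\bx_i$, and put $(ij)=\det(\bx_i,\bx_j)$. A local height of $\Delta_S$ at the place $v$ is given by
\[
\ell_{S,v}(x)=\log^+\min\left|\frac{(ii')(jj')}{(ij)(i'j')}\right|_v,
\]
where the minimum is over $i\neq j$ in $S$ and $i'\neq j'$ in $S^c$. At a prime $p$, this is $\log p$ times the intersection multiplicity of $x$ with $\Delta_S$. For $x\in M_{0,n}(\Q)$ define
\[
\log\cH_n(x)=\sum_v\sum_S\beta_{n,|S|}\,\ell_{S,v}(x),\qquad \log\Xi(x)=\sum_v\sum_{S\text{ large}}\ell_{S,v}(x).
\]
Then $\cH_n\asymp H^\theta$ by \eqref{beta}. A prime $p$ is \emph{bad} for $x$ if some $\ell_{S,p}(x)$ is positive, and $N(x)$ denotes the product of the bad primes. The functions $\cH_n$, $\Xi$ and $N$ are symmetric in the marked points and are at least $1$. All coefficients in \eqref{beta} are positive, so $\Xi$ and $N$ are bounded by a fixed power of $\cH_n$.

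\subsection{Distances and clusters}\label{clusters}
We represent $x\in\PP^1(\Q)$ by a primitive vector $\bx\in\Z^2$. Given $g\in G(\R)$, put
\[
h_g(x)=\frac{\|g\bx\|^2}{|\det g|},
\]
using the Euclidean norm. For two points $x_i,x_j$ put
\[
d_p(x_i,x_j)=|(ij)|_p,\qquad d_\infty(x_i,x_j)=\frac{|(ij)|}{\sqrt{h_g(x_i)h_g(x_j)}} .
\]
Thus $d_\infty$ is the sine of the angle between the lines $gx_i$ and $gx_j$. Each $d_v$ is a metric bounded by $1$, and each $d_p$ is an ultrametric. For $x_i\neq x_j$ we have
\begin{equation}\label{product}
\prod_vd_v(x_i,x_j)=\big(h_g(x_i)h_g(x_j)\big)^{-1/2},\qquad 1\leq|(ij)|^2\leq h_g(x_i)h_g(x_j).
\end{equation}

Let $X_n$ be the set of $n$-tuples of distinct points of $\PP^1(\Q)$. For $x\in X_n$ and a subset $S\subset\{1,\ldots,n\}$ with $|S|\geq2$, define
\[
\lambda_{S,v}(x)=\log^+\frac{\min_{i\in S,\,j\notin S}d_v(x_i,x_j)}{\max_{i,j\in S}d_v(x_i,x_j)},
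\]
where the numerator is $1$ if $|S|=n$. For an ultrametric, $\lambda_{S,v}$ is the logarithmic length of the interval of radii $r\leq1$ for which a disc of radius $r$ contains exactly the points indexed by $S$. Therefore
\begin{equation}\label{tree}
-\log d_v(x_i,x_j)=\sum_{S\ni i,j}\lambda_{S,v},\qquad \ell_{S,v}=\lambda_{S,v}+\lambda_{S^c,v}.
\end{equation}

A metric on $n$ points differs by a factor of at most $n$ from an ultrametric: take the minimum, over all chains joining two points, of the longest step. So \eqref{tree} holds at $v=\infty$ up to $O(1)$. The same applies to every identity below that we derive for ultrametrics.

\begin{lemma}\label{rooted}
Let $x\in X_n$ and $g\in G(\R)$, and suppose that $\sum_v\lambda_{\{1,\ldots,n\},v}(x)=O(1)$. Then
\[
\log\cH_n(x)=\sum_{i=1}^n\log h_g(x_i)-\theta_n\sum_v\sum_{|S|\geq3}\binom{|S|-1}{2}\lambda_{S,v}(x)+O(1).
\]
\end{lemma}
\begin{proof}
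Summing the logarithm of \eqref{product} over all pairs and using \eqref{tree}, we get
\[
\sum_i\log h_g(x_i)=\sum_v\sum_S\frac{|S|(|S|-1)}{n-1}\lambda_{S,v}+O(1).
\]
By \eqref{tree} and $\beta_{n,n-1}=0$, we also have $\log\cH_n=\sum_v\sum_{|S|<n}\beta_{n,|S|}\lambda_{S,v}+O(1)$. Now subtract, using
\begin{equation}\label{deficit}
\frac{k(k-1)}{n-1}-\beta_{n,k}=\theta_n\binom{k-1}{2}.\qedhere
\end{equation}
\end{proof}

\subsection{The quotient $Y_n$}\label{quotient}
Call $S\subset\{1,\ldots,n\}$ \emph{light} if $|S|<n/2$, or if $|S|=n/2$ and $1\notin S$. Exactly one part of each split is light. Let $U_n\subset(\PP^1_\Z)^n$ be the open subscheme on which every set of coinciding points is light. It is the stable locus for the weights $(3/2,1,\ldots,1)$, and there are no strictly semistable points. The quotient $Y_n=U_n/G$ is smooth and projective over $\Z$, and $U_n\to Y_n$ is a $G$-torsor. Such torsors with a marked point on the associated conic are trivial over $\Z$, $\Z_p$ and $\R$. Hence
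\begin{equation}\label{orbits}
\begin{gathered}
Y_n(\Q)=U_n(\Z)/G(\Z),\qquad Y_n(\Q_p)=U_n(\Z_p)/G(\Z_p),\\
Y_n(\R)=U_n(\R)/G(\R).
\end{gathered}
\end{equation}

There is a birational morphism $R:\Mb_{0,n}\to Y_n$; see \cite{Kap93} and \cite[Section 8]{Has03}. Its exceptional divisors are the $\Delta_S$ with $S$ large. Their complement $V$ is mapped isomorphically to the locus where no three points coincide.

The complement of $U_n$ has codimension at least two. So $\mathrm{Pic}(Y_n)$ is the lattice of vectors in $\Z^n$ with even sum, $-K_{Y_n}=(2,\ldots,2)$, and the effective cone is generated by the classes of the brackets $(ij)$. The dual cone is $\{t\in\R^n:t_i+t_j\geq0\text{ for }i\neq j\}$, and the dual lattice has covolume $1/2$. At most one coordinate of such a $t$ is negative. Thus Peyre's constant is
\[
\alpha(Y_n)=\frac{2}{(n-1)!}\int_{t_i+t_j\geq0}e^{-2\sum t_i}\,dt=\frac{2^{1-n}}{(n-1)!}\Big(1+\frac{n}{n-2}\Big)=\alpha_n .
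\]
For example, $\alpha_5=1/144$, the known value for the quintic surface. The cohomological factor in the predicted constant is $1$, because the Galois action on the Picard group is trivial.

A $v$-adic metric on $-K_{Y_n}$ amounts to a positive continuous function $H_{0,v}(\bx_1,\ldots,\bx_n)$ on the tuples of vectors lying over $U_n(\Q_v)$. This function is homogeneous of degree $2$ in each vector, and $g\in\mathrm{GL}_2(\Q_v)$ multiplies it by $|\det g|_v^n$. For the \emph{model metric} at $p$ it equals $1$ on primitive vectors lying over $U_n(\Z_p)$. An adelic metric is the model metric at almost all primes, and $H_0=\prod_vH_{0,v}$. Take $\bx_1=(1,0)$ and $\bx_i=(x_i,1)$ for $i\geq2$, with $x_2=0$ and $x_3=1$. The Tamagawa measure is then
\[
\tau_0=\tau_{0,\infty}\prod_p\Big(1-\frac1p\Big)^n\tau_{0,p},\qquad \tau_{0,v}=\frac{dx_4\cdots dx_n}{H_{0,v}} .
\]

\subsection{The predicted constant on $\Mb_{0,n}$}\label{constant}
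We will treat all classes of the form
\begin{equation}\label{L}
L=\theta\kappa+\sum_{S\text{ large}}e_S\Delta_S,\qquad e_S\in\Q_{\geq0}.
\end{equation}
By \eqref{adjoint}, $K+L$ is effective and its support is exactly the exceptional divisor of $R$. Hence $a=1$ and $b=\operatorname{rank}\mathrm{Pic}(Y_n)=n$.

The invariant $\prod_{i<j}(ij)$ has degree $n-1$ in each point, and it vanishes to order $\binom k2$ along $\Delta_S$ when $S$ is light of size $k$. So \eqref{deficit} gives
\begin{equation}\label{compare}
R^*(-K_{Y_n})=\theta\kappa+\sum_{S\text{ large}}\epsilon_S\Delta_S,\qquad \epsilon_S=\theta\binom{k-1}{2}>0,
\end{equation}
where $k$ is the size of the light part.

Fix an adelic metric on a multiple of $L$, and let $H_L$ be the resulting height for $L$. Then $H_L=H_0/\prod_vW_v$, where $\log W_v$ is the local height of the divisor $\sum(\epsilon_S-e_S)\Delta_S$ defined by the two metrics. The function $W_v$ is positive and continuous on $V(\Q_v)$, and
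\begin{equation}\label{W}
\log W_v=\sum_{S\text{ large}}(\epsilon_S-e_S)\,\ell_{S,v}+O(1),
\end{equation}
with no error term for almost all $v$. The measure of Batyrev and Tschinkel is
\[
\tau_L=\tau_{L,\infty}\prod_p\Big(1-\frac1p\Big)^n\tau_{L,p},\qquad \tau_{L,v}=W_v\,\tau_{0,v}.
\]

This measure is finite. Indeed, up to a bounded factor that is $1$ for almost all $v$, the measure $\tau_{L,v}$ is a local Tamagawa measure of $\Mb_{0,n}$ multiplied by $\exp(-\sum_Sc_S\ell_{S,v})$. Here $c_S\geq1/3$ is the coefficient of the large split $S$ in $K+L$. So every local mass is finite, and for almost all $p$ it equals
\[
\frac{\#V(\F_p)}{p^{n-3}}+O(p^{-4/3})=1+\frac np+O(p^{-4/3}),
\]
since $\#V(\F_p)=\big((p+1)^n+O(p^{n-2})\big)/(p^3-p)$.

\section{Counting configurations in plane lattices}\label{lattices}
The goal of this section is to count tuples $x\in X_n$ with $\prod_ih_g(x_i)\leq B$, on average over $g$. Let $\mu$ be the Haar measure on $G(\R)$ for which $G(\R)/G(\Z)$ has volume $1$, and put
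\[
c=\frac{\pi}{2\zeta(2)}.
\]
For each $g$ choose a point $x_g$ minimizing $h_g$, and put $y(g)=1/h_g(x_g)$. Then $y(g)\geq\sqrt3/2$. By \eqref{product}, every point $x$ of $\cP_g=\PP^1(\Q)\setminus\{x_g\}$ has $h_g(x)\geq y(g)$. Siegel's formula \cite{Sie45} says that the mean number of points with $h_g<T$ is $cT$. For $T\leq1$ there is at most one such point, so
\begin{equation}\label{cusp}
\mu\{g\in G(\R)/G(\Z):y(g)>t\}=c/t\qquad(t\geq1).
\end{equation}

\subsection{Single points}
We need an upper bound and an asymptotic formula, both uniform in $g$.
\begin{lemma}\label{gap}
Let $z_v\in\PP^1(\Q)$ and $0<a_v\leq1$, with $a_v=1$ for almost all $v$. The number of $x\in\PP^1(\Q)$ with $h_g(x)\leq T$ and $d_v(x,z_v)\leq a_v$ for all $v$ is $O(1+T\prod_va_v)$, with an absolute constant.
\end{lemma}
\begin{proof}
Two such points are at $p$-adic distance at most $a_p$. By \eqref{product}, their real distance is therefore at least $(T\prod_pa_p)^{-1}$. All the lines $gx$ lie in an arc of length $O(a_\infty)$.
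\end{proof}
In particular, $\#\{x\in\cP_g:h_g(x)\leq T\}\ll T$ for all $T>0$.

Let $\Omega=\prod_v\PP^1(\Q_v)$. The compact group $\mathbf{K}=\mathrm{SO}(2)\times\prod_pG(\Z_p)$ acts transitively on $\Omega$. Let $\nu=\prod_v\nu_v$ be the invariant probability measure. We let $G(\R)$ act on $\Omega$ through the real component, so that $gx\in\Omega$ for $x\in\PP^1(\Q)$.
\begin{lemma}\label{single}
Let $u$ be a continuous function on $\Omega$. As $T/y(g)\to\infty$, uniformly in $g$,
\[
\sum_{x\in\cP_g,\ h_g(x)\leq T}u(gx)=\Big(c\int u\,d\nu+o(1)\Big)T .
\]
\end{lemma}
\begin{proof}
It suffices to treat the indicator function of the set given by an arc $I\subset\PP^1(\R)$ and a class in $\PP^1(\Z/q)$. Assume $|\det g|=1$ and write $y=y(g)$. Up to sign, we are counting primitive vectors $\bx\notin\Z\bx_g$ that lie in one of $\varphi(q)$ primitive classes modulo $q$, and for which $g\bx$ lies in a double sector of radius $\sqrt T$ and area $\pi T\nu_\infty(I)$.

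Remove the primitivity condition by M\"obius inversion over integers $d$ prime to $q$. Vectors outside $\Z\bx_g$ have $\|g\bx\|^2\geq y$, so only $d\leq\sqrt{T/y}$ contribute. The shortest vector of $g\Z^2$ has length $y^{-1/2}$. Hence the number of admissible vectors divisible by $d$ is
\[
\frac{\varphi(q)}{q^2d^2}\,\pi T\nu_\infty(I)+O_q\Big(\frac{\sqrt{Ty}}{d}\Big).
\]
Summing over $d$ and dividing by $2$ gives
\[
\frac{cT\nu_\infty(I)}{\#\PP^1(\Z/q)}+O_q\big(\sqrt{Ty}\,\log(2+T/y)\big).\qedhere
\]
\end{proof}

\subsection{The average over lattices}
For a function $F$ on $\Omega^n$ that is invariant under the diagonal action of $\mathbf{K}$, define
\[
\Sigma_B(F)=\int_{G(\R)/G(\Z)}\ \sum_{x\in X_n,\ \prod_ih_g(x_i)\leq B}F(gx)\ d\mu(g).
\]
The invariance ensures that the sum depends only on the coset of $g$. We use the same notation for $G(\Z)$-invariant functions on $X_n$, with $F(x)$ in place of $F(gx)$.
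\begin{proposition}\label{average}
If $F$ is continuous and $\mathbf{K}$-invariant on $\Omega^n$, then
\[
\Sigma_B(F)=\Big(\frac{2c^n}{(n-2)\,(n-2)!}\int F\,d\nu^n+o(1)\Big)B(\log B)^{n-1}.
\]
\end{proposition}
\begin{proof}
Let $m\geq3$ and let $E$ be a continuous function on $\Omega^m$. Denote by $Z_m(g,T;E)$ the sum of $E(gx)$ over the $m$-tuples of distinct points of $\cP_g$ with $\prod_ih_g(x_i)\leq T$. Put $y=y(g)$ and $\Lambda=\log(T/y^m)$. The sum is empty if $\Lambda<0$. We claim that it is $O(T(1+\Lambda)^{m-1}\sup|E|)$ for $\Lambda\geq0$, and that
\begin{equation}\label{Z}
Z_m(g,T;E)=\Big(\frac{c^m}{(m-1)!}\int E\,d\nu^m+o(1)\Big)T\Lambda^{m-1}\qquad(\Lambda\to\infty),
\end{equation}
uniformly in $g$ and for $E$ in a compact set of continuous functions.

By uniform approximation we may take $E=u_1\otimes\cdots\otimes u_m$ with $u_i\geq0$. Consider the measures
\[
y^{-1}\sum_{x\in\cP_g}u_i(gx)\,\delta_{h_g(x)/y}
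\]
on $[1,\infty)$. By Lemmas~\ref{gap} and~\ref{single}, their mass on $[1,t]$ is $O(t)$, and it is $(c\int u_i\,d\nu+o(1))t$ as $t\to\infty$, uniformly in $g$. If repeated entries are allowed, the sum we want is $y^m$ times the mass of their multiplicative convolution on $[1,e^\Lambda]$. Partial summation gives both assertions for this sum. The tuples with a repeated entry contribute
\[
\ll\sum_{x\in\cP_g}\frac{T}{h_g(x)^2}(1+\Lambda)^{m-3}\ll T(1+\Lambda)^{m-3},
\]
which proves the claim.

A tuple in $X_n$ contains $x_g$ at most once. So the integrand of $\Sigma_B(F)$ equals
\[
Z_n(g,B;F)+\sum_{i=1}^nZ_{n-1}(g,By;F_i),
\]
where $F_i$ is obtained from $F$ by setting the $i$-th variable equal to $gx_g$. The functions $F_i$ range over a compact set. Since $\mathbf{K}$ is transitive on $\Omega$, each has the same integral as $F$. Call this integral $J$.

By \eqref{Z} and dominated convergence, the first term integrates to
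\[
\Big(\frac{c^nJ}{(n-1)!}+o(1)\Big)B(\log B)^{n-1}.
\]
In each of the other $n$ terms, $\Lambda=\log(B/y^{n-2})$. The range $y<1$ contributes $O(B(\log B)^{n-2})$. By \eqref{cusp}, any range in which $\Lambda$ is bounded contributes $O(B)$. So, up to $o(B(\log B)^{n-1})$, each of these terms integrates to
\[
\frac{c^{n-1}J}{(n-2)!}\int_1^{B^{1/(n-2)}}By\,\Big(\log\frac{B}{y^{n-2}}\Big)^{n-2}\,\frac{c\,dy}{y^2}=\frac{c^nJ\,B(\log B)^{n-1}}{(n-2)\,(n-1)!}.
\]
Adding the $n+1$ contributions gives the result.
\end{proof}

We also need two sieve estimates. For $A\geq1$ and a nonzero integer $m$, put
\[
w_A(m)=\prod_{p\mid m}(1+Ap^{-1/4})=\sum_{q\mid m,\ q\text{ squarefree}}A^{\omega(q)}q^{-1/4},
\]
where $\omega(q)$ is the number of prime factors of $q$.
\begin{lemma}\label{sieve}
\begin{enumerate}
\item If $F(x)=w_A\big(\prod_{i<j}(ij)\big)$, then $\Sigma_B(F)\ll_AB(\log B)^{n-1}$.
\item Let $F$ be the indicator function of the tuples in which three points are congruent modulo some prime $p>P$. Then $\Sigma_B(F)\ll P^{-1}B(\log B)^{n-1}$.
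\end{enumerate}
\end{lemma}
\begin{proof}
Divide $X_n$ into boxes $T_i/2<h_g(x_i)\leq T_i$, where the $T_i$ are integral powers of $2$. Suppose that, for every $g$, the sum of $F$ over each box is $O(M\prod_i\max(1,T_i))$. We first show that then $\Sigma_B(F)\ll MB(\log B)^{n-1}$.

By \eqref{product}, a nonempty box has $T_iT_j\geq1$ for $i\neq j$. So at most one $T_i$ is less than $1$. In that case \eqref{cusp} shows that the box is empty outside a set of $g$ of measure $O(T_i)$. Hence every box contributes $O(M\prod_iT_i)$ to the integral. The conditions $T_iT_j\geq1$ and $\prod_iT_i\leq2^nB$ force $|\log T_i|\ll\log B$. So there are $O((\log B)^{n-1})$ relevant boxes for each value of $\prod_iT_i$, and the bound follows.

For (1), we have $F\leq\sum_{i<j}w_{A'}((ij))$ for a suitable $A'$. We may thus take $F=w_{A'}((12))$ and $T_1\leq T_2$. Then $1\leq|(12)|\leq T_2$. For fixed $x_1$, Lemma~\ref{gap} bounds the sum over $x_2$ by
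\[
\ll\sum_{q\leq T_2}(A')^{\omega(q)}q^{-1/4}\,\frac{T_2}{q}\ll_AT_2 .
\]
Each other point has $O(\max(1,T_i))$ possible values, so we can take $M=1$.

For (2), we may suppose that the congruent points are $x_1,x_2,x_3$ and that $T_1\leq T_2\leq T_3$. Since $p$ divides $(12)$, we have $p\leq T_2$. For fixed $x_1$ and $p$, Lemma~\ref{gap} therefore leaves $O(T_2T_3/p^2)$ choices of $(x_2,x_3)$. Summing over $p>P$, we can take $M=1/P$.
\end{proof}

\section{Rational points on the GIT quotient}\label{gitsection}
In this section we prove Theorem~\ref{git}. We will use the following standard observation several times. Suppose that a count weighted by $F$, under the condition $\text{height}\leq B$, has main term $\mathcal{I}(F)B(\log B)^{n-1}$ for a fixed measure $\mathcal{I}$ and all continuous $F$. Let $\rho$ be continuous and positive on the support of $F$. Then the count under the condition $\rho\cdot\text{height}\leq B$ has main term $\mathcal{I}(F/\rho)B(\log B)^{n-1}$. To see this, write $F=\sum_j\chi_j(\rho)F$ for a fine partition of unity $(\chi_j)$ on $\R_{>0}$. We call this \emph{rescaling the height}. It applies to Proposition~\ref{average} when $\rho$ is $\mathbf{K}$-invariant.

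\begin{proof}[Proof of Theorem~\ref{git}]
After rescaling the height, we may assume that the metric is the model metric at every prime. We may also assume that $f$ depends on finitely many places. The function $\rho=H_{0,\infty}/\prod_i\|\bx_i\|^2$ is positive, continuous and $\mathrm{SO}(2)$-invariant on $U_n(\R)$. For $x\in U_n(\Z)$ and any $g\in G(\R)$,
\[
H_0(x)=\rho(gx)\prod_ih_g(x_i).
\]

The group $G(\R)$ acts properly on $U_n(\R)$, with compact quotient. So there is a continuous, compactly supported, $\mathrm{SO}(2)$-invariant function $\phi\geq0$ on $U_n(\R)$ with $\int_{G(\R)}\phi(gx)\,d\mu(g)=1$ for all $x$. The group $G(\Z)$ acts freely on $X_n$. Hence \eqref{orbits} and unfolding give
\begin{equation}\label{unfold}
\sum_{\substack{x\in M_{0,n}(\Q)\\ H_0(x)\leq B}}f(x)=\int_{G(\R)/G(\Z)}\ \sum_{\substack{x\in X_n\cap U_n(\Z)\\ \rho(gx)\prod_ih_g(x_i)\leq B}}\phi(gx)f(x)\ d\mu(g).
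\end{equation}

If $x\notin U_n(\Z_p)$, then three of its points are congruent modulo $p$. Let us impose the condition $x\in U_n(\Z_p)$ only for $p\leq P$, where $P$ exceeds the primes on which $f$ depends. Since $\rho$ is bounded below on the support of $\phi$, Lemma~\ref{sieve}(2) shows that this changes \eqref{unfold} by $O_f(P^{-1}B(\log B)^{n-1})$. The new weight
\[
F_P=\phi\cdot f\cdot\prod_{p\leq P}\mathbf{1}_{U_n(\Z_p)}
\]
is continuous and $\mathbf{K}$-invariant on $\Omega^n$. Apply Proposition~\ref{average}, rescale the height by $\rho$, and let $P\to\infty$. We find that \eqref{unfold}, divided by $B(\log B)^{n-1}$, tends to
\begin{equation}\label{limit}
\frac{2c^n}{(n-2)\,(n-2)!}\ \lim_{P\to\infty}\int\frac{F_P}{\rho}\,d\nu^n .
\end{equation}

It remains to compare $\nu^n$ with $\tau_0$. Identify $G$ with the space of triples of distinct points, and let $\omega_G$ be the invariant form
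\[
\frac{dx_1\,dx_2\,dx_3}{(x_1-x_2)(x_2-x_3)(x_3-x_1)} .
\]
It gives $G(\Z_p)$ the volume $1-p^{-2}$. It gives $G(\R)/G(\Z)$ the volume $2\zeta(2)$, because the Tamagawa number of $G$ is $2$. The invariant measure $dx_1\cdots dx_n/H_{0,v}$ on $U_n(\Q_v)$ is the product of $|\omega_G|_v$ along the orbits and $\tau_{0,v}$ on the quotient. On $U_n(\Z_p)$ it equals $(1+1/p)^n\nu_p^n$, and on $U_n(\R)$ it equals $\pi^n\rho^{-1}\nu_\infty^n$. Therefore
\[
\lim_{P\to\infty}\int\frac{F_P}{\rho}\,d\nu^n=\frac{2\zeta(2)}{\pi^n}\prod_p(1-p^{-2})^{1-n}\int f\,d\tau_0=\frac{2}{(2c)^n}\int f\,d\tau_0 .
\]
So \eqref{limit} equals $\alpha_n\int f\,d\tau_0$.
\end{proof}

\section{An upper bound near the boundary}\label{upper}
Our next objective is an upper bound of the correct order for a height slightly smaller than $\cH_n$. The proof is by induction on $n$, and the weight $w_A$ is included so that the induction closes.
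\begin{proposition}\label{bound}
For every $n\geq5$ there is an $\eta>0$ such that, for all $A\geq1$,
\[
\sum_{x\in M_{0,n}(\Q),\ \cH_n(x)\Xi(x)^{-\eta}\leq B}w_A(N(x))\ll_AB(\log B)^{n-1}.
\]
\end{proposition}
We first show that one can always forget a marked point so that the height drops by a power. Write $x^{(i)}$ for the configuration obtained by forgetting $x_i$.
\begin{lemma}\label{forget}
Let $n\geq6$. There is a $\delta\in(0,1/3)$ such that every $x\in M_{0,n}(\Q)$ has an index $i$ with $\cH_{n-1}(x^{(i)})\ll\cH_n(x)^{1-3\delta}$.
\end{lemma}
\begin{proof}
The $i$-th forgetful map pulls $\Delta_S$ back to $\Delta_S+\Delta_{S\cup\{i\}}$. Hence
\[
\sum_{i=1}^n\log\frac{\cH_n(x)}{\cH_{n-1}(x^{(i)})}=\sum_v\sum_Sb_{|S|}\,\ell_{S,v}(x)+O(1),
\]
where
\[
b_k=n\beta_{n,k}-(n-k)\beta_{n-1,k}-k\beta_{n-1,k-1}=\frac{2\big(n(n-1)-3k(n-k)\big)}{(n-1)(n-3)(n-4)} .
\]
Every $b_k$ is positive, since $3k(n-k)\leq3n^2/4<n(n-1)$. So the sum is at least a fixed positive multiple of $\log\cH_n(x)$, up to $O(1)$. Take for $i$ the index of its largest term.
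\end{proof}

Next we describe the height on a fiber of the last forgetful map. Let $n\geq6$ and $x'\in M_{0,n-1}(\Q)$. Using \eqref{orbits}, lift $x'$ to a tuple $(x_1,\ldots,x_{n-1})\in U_{n-1}(\Z)$. Choose $g$ so that $gx'$ lies in a fixed compact subset of $U_{n-1}(\R)$. With these choices:
\begin{equation}\label{spread}
\parbox{0.82\textwidth}{any set of more than $(n-1)/2$ points of $x'$ has diameter $1$ for every $d_p$, and diameter $\gg1$ for $d_\infty$.}
\end{equation}
Together with \eqref{tree}, this implies
\begin{equation}\label{Xi}
\log\Xi(x')=\sum_v\sum_{|S|\geq3}\lambda_{S,v}(x')+O(1).
\end{equation}
Given a further point $x_n$, let $r_{1,v}\leq\cdots\leq r_{n-1,v}$ be its $v$-adic distances to the points of $x'$, and put $r_{n,v}=1$. Put also $\gamma=\theta_{n-1}-\theta_n>0$.
\begin{lemma}\label{fiber}
If $0<\eta\leq\min(\gamma/2,1/12)$, then $x=(x',x_n)$ satisfies
\[
\cH_n(x)\,\Xi(x)^{-\eta}\gg\cH_{n-1}(x')\,\Xi(x')^{\gamma/2}\,h_g(x_n)\prod_vr_{2,v}\Big(\frac{r_{3,v}}{r_{2,v}}\Big)^{1/4}.
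\]
\end{lemma}
\begin{proof}
Consider first an ultrametric, and omit $v$ from the notation. For $S\subset\{1,\ldots,n-1\}$ with $|S|\geq2$ we have $\lambda_S(x')=\lambda_S(x)+\lambda_{S\cup\{n\}}(x)$. Moreover,
\[
\sum_{|S|=k}\lambda_{S\cup\{n\}}(x)=\log(r_{k+1}/r_k).
\]
By \eqref{spread}, Lemma~\ref{rooted} applies to both $x$ and $x'$. Subtracting the two formulas gives
\begin{multline*}
\log\frac{\cH_n(x)}{\cH_{n-1}(x')}=\log h_g(x_n)+\gamma\sum_v\sum_{|S|\geq3}\binom{|S|-1}{2}\lambda_{S,v}(x')\\
-\sum_v\sum_{k=2}^{n-1}\theta_n(k-1)\log\frac{r_{k+1,v}}{r_{k,v}}+O(1).
\end{multline*}
The second term on the right is at least $\gamma\log\Xi(x')+O(1)$, by \eqref{Xi}. In the last sum, the terms with $k>(n-1)/2$ contribute $O(1)$, by \eqref{spread}. The other terms have $\theta_n(k-1)\leq1$. Using this for $k\geq3$, we get
\[
\cH_n(x)\gg\cH_{n-1}(x')\,\Xi(x')^{\gamma}\,h_g(x_n)\prod_v\Big(\frac{r_{2,v}}{r_{3,v}}\Big)^{\theta_n}r_{3,v}.
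\]
The same identities give
\begin{align*}
\log\Xi(x)&\leq\sum_v\sum_{|S|\geq3}\lambda_{S,v}(x)+O(1)\\
&=\log\Xi(x')+\sum_v\log\frac{r_{3,v}}{r_{2,v}}+O(1).
\end{align*}
The lemma follows, since $\gamma-\eta\geq\gamma/2$ and $\theta_n+\eta\leq2/3+1/12=3/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bound}]
If $n=5$, then $\Xi=1$ and $\cH_5\asymp H_0$. The identity \eqref{unfold} holds for any function $f$ on $M_{0,5}(\Q)$, and every bad prime divides $\prod_{i<j}(ij)$. So the bound follows from Lemma~\ref{sieve}(1).

Let $n\geq6$, and take $\delta$ from Lemma~\ref{forget}. Choose $\eta$ as in Lemma~\ref{fiber}, and so small that $\cH_n\Xi^{-\eta}\leq B$ implies $\cH_n\leq B^{1+\delta}$. By Lemma~\ref{forget} and symmetry, it suffices to sum over the points $x=(x',x_n)$ with
\begin{equation}\label{base}
\cH_{n-1}(x')\ll B^{1-2\delta}.
\end{equation}
Fix such an $x'$, with its lift and $g$ as above, and put
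\[
T=\frac{B}{\cH_{n-1}(x')\,\Xi(x')^{\gamma/2}} .
\]

\emph{Step 1: sorting the points of the fiber.} For $j<n$, let $s_{2,v}(j)\leq s_{3,v}(j)$ be the distances from $x_j$ to its nearest and second nearest neighbors in $x'$. We define the \emph{type} of $x_n$ at $v$ to be the pair $(j_v,a_v)$, where $x_{j_v}$ is a point of $x'$ nearest to $x_n$, and $a_v=r_{2,v}$. At the real place we round $a_v$ up to a power of $2$. At a prime $p$ we identify all types with $a_p=1$, and call this type trivial.

By the triangle inequality,
\[
d_v(x_n,x_{j_v})\leq a_v,\qquad s_{2,v}(j_v)\leq2r_{2,v},\qquad s_{3,v}(j_v)\leq2r_{3,v},
\]
and the factors $2$ can be dropped at the primes. In particular, the type is trivial at every prime that is not bad for $x'$. For a collection of types $t=(j_v,a_v)_v$, put
\[
m(t)=\prod_v\min\Big(1,\frac{a_v}{s_{3,v}(j_v)}\Big)^{1/4}.
\]
If $x_n$ has type $t$ and $\cH_n(x)\Xi(x)^{-\eta}\leq B$, then Lemma~\ref{fiber} gives
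\begin{equation}\label{typebound}
h_g(x_n)\ll\frac{T\,m(t)}{\prod_va_v}.
\end{equation}

\emph{Step 2: summing over the types.} Let $D=\prod_{i<j<n}|(ij)|$. By \eqref{tree}, \eqref{spread} and \eqref{base}, $D\leq B^{O(1)}$. There are at most $1+n\operatorname{ord}_pD$ types at $p$, and likewise $O(\log B)$ types at the real place. By the divisor bound, the number of collections $t$ is $O_\varepsilon(B^\varepsilon)$ for every $\varepsilon>0$.

Define the integer $k_p$ by $k_p\log p=\sum_{|S|\geq3}\lambda_{S,p}(x')$. Then $s_{3,p}(j)\geq p^{-k_p}$ for all $j$. So the $p$-factor of $m(t)$, summed over the types at $p$, is at most
\[
1+n\Big(k_p+\sum_{i\geq1}p^{-i/4}\Big)\leq(1+k_p)^n\,(1+7np^{-1/4}).
\]
The same computation at the real place gives $O(1+\log\Xi(x'))$. We have $\prod_pp^{k_p}\ll\Xi(x')$ by \eqref{Xi}. Hence the divisor bound gives
\[
\sum_tm(t)\ll\Xi(x')^{\gamma/2}\,w_{7n}(N(x')),
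\]
that is,
\begin{equation}\label{mass}
T\sum_tm(t)\ll\frac{B}{\cH_{n-1}(x')}\,w_{7n}(N(x')).
\end{equation}

\emph{Step 3: the new bad primes.} Write $N(x)=N(x')Q$. Modulo each prime dividing $Q$, the points of $x'$ are distinct and $x_n$ is congruent to one of them. Since $Q\leq B^{O(1)}$, the divisors $q>B^\delta$ of $Q$ contribute $O_A(1)$ to $w_A(Q)$. Therefore
\[
w_A(N(x))\ll_Aw_A(N(x'))\sum_{q\mid Q,\ q\leq B^\delta}A^{\omega(q)}q^{-1/4}.
\]

Fix $t$ and a squarefree $q$ prime to $N(x')$. The condition $q\mid Q$ confines $x_n$ to at most $n^{\omega(q)}$ classes modulo $q$, and the type is trivial at the primes dividing $q$. By \eqref{typebound} and Lemma~\ref{gap}, each class contains $O(1+Tm(t)/q)$ of the points under consideration. So the sum of $w_A(N(x))$ over the fiber is
\begin{align*}
&\ll_Aw_A(N(x'))\sum_{q\leq B^\delta}\frac{(nA)^{\omega(q)}}{q^{1/4}}\sum_t\Big(1+\frac{T\,m(t)}{q}\Big)\\
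&\ll_Aw_{A'}(N(x'))\Big(B^\delta+\frac{B}{\cH_{n-1}(x')}\Big),
\end{align*}
where $A'$ depends only on $A$ and $n$. The second line uses the count of types and \eqref{mass}.

\emph{Step 4: summing over the base.} Since $\Xi\geq1$, the induction hypothesis gives
\[
\sum_{\cH_{n-1}(x')\leq B'}w_{A'}(N(x'))\ll_AB'(\log B')^{n-2}\qquad(B'\geq2).
\]
Sum the bound of Step 3 over the range \eqref{base}. The first term contributes $O_A(B^{1-\delta}(\log B)^{n-2})$. By partial summation, the second contributes $O_A(B(\log B)^{n-1})$.
\end{proof}

\section{The asymptotic formula on $\Mb_{0,n}$}\label{asymptotic}
We now combine Theorem~\ref{git} with Proposition~\ref{bound}.
\begin{theorem}\label{general}
Let $n\geq5$, and let $L$ be a class of the form \eqref{L} with any adelic metric. For every continuous function $f$ on $\Mb_{0,n}(\A)$,
\[
\sum_{x\in M_{0,n}(\Q),\ H_L(x)\leq B}f(x)=\Big(\alpha_n\int f\,d\tau_L+o(1)\Big)B(\log B)^{n-1}.
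\]
\end{theorem}
\begin{proof}
We may assume that $f$ depends on finitely many places. Let $P$ exceed the primes among them and the primes at which \eqref{W} has an error term. We write $v\leq P$ for the real place together with the primes up to $P$. Put
\[
W_{\leq P}=\prod_{v\leq P}W_v,\qquad W=\prod_vW_v,\qquad W^*=\exp\Big(\sum_v\sum_{S\text{ large}}\epsilon_S\ell_{S,v}\Big).
\]
By \eqref{W}, both $W$ and $W_{\leq P}$ are $O(W^*)$, uniformly in $P$. By \eqref{compare}, $H_0/W^*\asymp\cH_n$.

The set where $\sum_{v\leq P}\sum_{S\text{ large}}\ell_{S,v}\leq\log P$ is relatively compact in $\prod_{v\leq P}V(\Q_v)$. Choose a continuous, compactly supported function $\chi_P$ on this product, with values in $[0,1]$, that equals $1$ on that set. Since $V$ is open in $Y_n$, the function $\chi_Pf$ is continuous on $Y_n(\A)$. Theorem~\ref{git} and rescaling of the height give
\begin{equation}\label{truncated}
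\sum_{H_0/W_{\leq P}\leq B}\chi_Pf=\Big(\alpha_n\int\chi_Pf\,W_{\leq P}\,d\tau_0+o(1)\Big)B(\log B)^{n-1},
\end{equation}
where the sum is over $M_{0,n}(\Q)$.

We compare this with the sum in the theorem. If $\Xi(x)\leq P$, then $\chi_P(x)=1$. In this case $\ell_{S,p}(x)=0$ for all large $S$ and all $p>P$, because it is a multiple of $\log p$. Hence $W(x)=W_{\leq P}(x)$, and $x$ contributes equally to the two sums. If $\Xi(x)>P$ and $x$ contributes to either sum, then $\cH_n(x)\ll B$, and so
\[
\cH_n(x)\,\Xi(x)^{-\eta}\ll BP^{-\eta}.
\]
By Proposition~\ref{bound}, the two sums therefore differ by $O_f(P^{-\eta}B(\log B)^{n-1})$.

Finally let $P\to\infty$. The function $W^*$ is $\tau_0$-integrable, by Section~\ref{constant} applied to $\theta\kappa$ and monotone convergence. In particular, $\sum_v\sum_{S\text{ large}}\ell_{S,v}$ is finite almost everywhere. So $\chi_PW_{\leq P}\to W$ almost everywhere. By dominated convergence, the integral in \eqref{truncated} tends to $\int fW\,d\tau_0=\int f\,d\tau_L$.
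\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{general} with $L=\theta\kappa$, $H_L=H^\theta$ and $f=1$, and with $B^\theta$ in place of $B$. It remains to identify the local measures. In terms of vectors,
\[
H_v=\prod_{m=4}^n\ \max_{2\leq k<m}\Big|(1k)\prod_{2\leq l<m,\ l\neq k}(lm)\Big|_v .
\]
This has degree $n-3$ in each vector, and it does not vanish when no three points coincide. So $H_{0,v}/H_v^\theta$ is a positive continuous function on $V(\Q_v)$, and it is the function $W_v$. Hence $\tau_{L,v}=dx_4\cdots dx_n/H_v^\theta$, which has mass $\sigma_v$.
\end{proof}

\begin{example}
Let $n=6$. The large splits give ten disjoint copies of $\PP^1\times\PP^1$, each with coefficient $1/3$ in \eqref{adjoint}. Since $\#\Mb_{0,6}(\F_p)=p^3+16p^2+16p+1$, the description of $\tau_{L,p}$ in Section~\ref{constant} gives
\[
\sigma_p=1+\frac6p-\frac4{p^2}-\frac9{p^3}+\frac{10(p+1)^2(p-1)}{p^3(p^{4/3}-1)} .
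\]
Here $\alpha_6=1/1536$ and $\theta=2/3$. So the number of points of $M_{0,6}(\Q)$ of height at most $B$ is asymptotic to
\[
\frac{\sigma_\infty}{11664}\prod_p\Big(1-\frac1p\Big)^6\sigma_p\cdot B^{2/3}(\log B)^5 .
\]
\end{example}

\end{document}
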